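\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{quests}[thm]{Questions}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{Step}{Step}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pgen}{p^{\mathrm{gen}}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\divisor}{div}

\begin{document}

\title[Describing semialgebraic sets by few polynomials]{The number of polynomials needed to describe a semialgebraic set}
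\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a real algebraic set of dimension $d\geq 1$. Br\"ocker's invariant $p(V)$ is the least $r$ such that every semialgebraic subset of $V$ is a Boolean combination of sign conditions on $r$ polynomials. We determine its asymptotic behaviour by proving that $2^d\leq p(V)\leq 2^d+(d+2)^4$. The lower bound persists when analytic functions are allowed. We also show that describing $k$ semialgebraic sets simultaneously, away from a subset of smaller dimension, requires $2^{d-1}k$ polynomials in the worst case, up to an error that is logarithmic in $k$.
\end{abstract}

\maketitle

\section{Introduction}

Let $V\subset\R^n$ be a real algebraic set of dimension $d\geq 1$. Given subsets $S,W\subset V$, we say that functions $f_1,\dots,f_r$ \emph{describe $S$ on $W$} if there exists $\Phi\subset\{-1,0,1\}^r$ such that
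\begin{equation}
\label{describe}
S\cap W=\{x\in W\mid (\sgn f_1(x),\dots,\sgn f_r(x))\in\Phi\}.
\end{equation}
The semialgebraic subsets of $V$ are those that finitely many polynomials describe on~$V$.

If no restriction is put on the degrees of these polynomials, their number can be bounded in terms of $d$ alone. The best-known instance of this phenomenon is the theorem of Br\"ocker and Scheiderer \cite{Bro84,Sch89,Bro91}. It states that a finite system of strict polynomial inequalities on $V$ can be replaced with a system of $d$ such inequalities, that $d(d+1)/2$ suffice for nonstrict inequalities, and that both bounds are optimal. The subject of this article is the corresponding problem for arbitrary semialgebraic sets: how large must $r$ be in \eqref{describe}?

We treat exact descriptions, for which $W=V$ (see \S\ref{parexact}), and generic descriptions, for which a subset of smaller dimension may be discarded (see \S\ref{pargeneric}).

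\subsection{Exact descriptions}
\label{parexact}

Let $p(V)$ be the least integer $r$ such that each semialgebraic subset of $V$ is described on $V$ by $r$ polynomials. The finiteness of this invariant is due to Br\"ocker (see \cite{Bro91}, and \cite{ABR96} for a systematic account of it and of related invariants). His method is to represent a multiple of the characteristic function of $S$, generically, as the signature of a quadratic form, and to bound the rank of this form. It leads to an upper bound for $p(V)$ of order $4^d$, and leaves open the true rate of growth. We know of no later improvement in the literature.

Our main result computes $p(V)$ up to an error that is polynomial in $d$.

\begin{thm}[Corollary \ref{corlower} and Theorem \ref{thexact}]
\label{th1}
Let $V$ be a real algebraic set of dimension $d\geq 1$. Then
$$2^d\leq p(V)\leq 2^d+(d+2)^4.$$
In particular, $p(\R^d)\sim 2^d$ as $d\to\infty$.
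\end{thm}

The set $V$ may be singular, reducible or noncompact. Each inequality holds in a stronger form. The lower bound comes from a local example, and applies to descriptions by real analytic functions (Proposition \ref{proplower}). In the upper bound, the set $\Phi$ in \eqref{describe} can be chosen to depend only on $d$, so that a single Boolean formula serves for all $V$ and all $S$ (Remark \ref{remuniversal}).

\subsection{Generic descriptions}
\label{pargeneric}

For $k\geq 1$, let $\pgen_k(V)$ be the least integer $r$ with the following property: for all semialgebraic subsets $S_1,\dots,S_k$ of $V$, there exist an algebraic subset $V'\subset V$ of dimension $<d$ and $r$ polynomials that describe every $S_l$ on $V\setminus V'$.

\begin{thm}[Corollary \ref{corlower} and Theorem \ref{thgeneric}]
\label{th2}
Let $V$ be a real algebraic set of dimension $d\geq 1$. For all $k\geq 1$, one has
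$$2^{d-1}k\leq \pgen_k(V)\leq 2^{d-1}k+3(d+1)^2(d+\lceil\log_2k\rceil).$$
\end{thm}

Thus $\pgen_k(V)/k$ tends to $2^{d-1}$ as $k\to\infty$, in each fixed dimension. The upper bound in Theorem \ref{th1} follows from the case $k=1$ of Theorem \ref{th2} by induction on~$d$.

\subsection{Separating the sheets of a covering}
\label{parmethod}

The proof of the upper bounds makes no use of quadratic forms. It starts from the classical observation that, by the Stone--Weierstrass theorem, a single function can be given arbitrary signs on the connected components of a compact real variety (see \cite{Bro80}).

After resolution of singularities, a semialgebraic set is generically a union of connected components of the complement of a normal crossings divisor. Up to $2^d$ of these components touch at a given point, and in general one function cannot separate them. The obstructions were analysed by Acquistapace, Andradas and Broglia \cite{AAB99}. We lift the components to a covering with $2^{d-1}$ sheets, where they touch only at isolated points, along opposite orthants. Contacts of this kind are harmless, as in the work of Averkov and Br\"ocker on basic closed sets \cite[\S2]{AB12}.

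We then cover the total space with slightly more than $2^{d-1}$ compact sets, called colours, each of which injects into the base. One function per colour suffices to record the semialgebraic set. The difficulty is that one must also say which function is to be read at a given point. This is again a semialgebraic datum, which could be as costly as the original one. Proposition \ref{propcolour} provides a colouring for which it costs only $O(d^3)$ further functions.

Our bounds do not give the exact value of $p(V)$, and we have not tried to optimize the error terms. Moreover, the Stone--Weierstrass theorem fails over nonarchimedean real closed fields, to which Br\"ocker's method does apply.

\begin{quests}
\begin{enumerate}[label=(\roman*), leftmargin=2em]
\item Is the difference $p(\R^d)-2^d$ bounded?
\item Does the upper bound in Theorem \ref{th1} hold over every real closed field?
\end{enumerate}
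\end{quests}

\section{Lower bounds}

In this section, we construct semialgebraic sets whose descriptions need many functions. We test signs along a flag of submanifolds, as is usual when fans and spaces of orderings are used to obstruct separation (see \cite{ABR96,AAB99}, and \cite{Ste84} for an early lower bound on the complexity of separating functions).

\subsection{Signs along a flag}

Let $\Omega:=(-1,1)^d$, with coordinates $(t,x)=(t,x_1,\dots,x_{d-1})$. Let $\Sigma\subset\{-1,0,1\}^{d-1}$ be the set of vectors of the form $(\eps_1,\dots,\eps_j,0,\dots,0)$, where $0\leq j\leq d-1$ and $\eps_1,\dots,\eps_j\in\{\pm1\}$. It has $2^d-1$ elements.

Given an integer $w\geq 1$, we associate with $t\in(-1,1)$ and $\eps\in\Sigma$ the arc
$$\gamma_{t,\eps}(s):=\big(t,\eps_1s,\eps_2s^{w},\dots,\eps_{d-1}s^{w^{d-2}}\big),\qquad 0<s<1.$$
For $\alpha\in\N^{d-1}$, we write $|\alpha|:=\sum_i\alpha_i$ and $\eps^\alpha:=\prod_i\eps_i^{\alpha_i}$, with the convention $0^0=1$.

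\begin{lem}
\label{lemflag}
Let $f$ be a nonzero real analytic function on $\Omega$. There exist $\alpha\in\N^{d-1}$ and a nonzero real analytic function $c$ on $(-1,1)$ with the following property. If $w>|\alpha|$, if $c(t)\neq0$ and if $\eps\in\Sigma$, then
$$\sgn f(\gamma_{t,\eps}(s))=\sgn(c(t))\,\eps^\alpha\quad\text{for all small enough }s>0.$$
\end{lem}

\begin{proof}
Let $\sum_\beta c_\beta(t)x^\beta$ be the Taylor expansion of $f$ in the variables $x$. The $c_\beta$ are analytic on $(-1,1)$, and they are not all zero. Order $\N^{d-1}$ lexicographically, comparing the last coordinates first. Let $\alpha$ be the least exponent such that $c_\alpha$ is not identically zero, and set $c:=c_\alpha$.

Write $\eps=(\eps_1,\dots,\eps_j,0,\dots,0)$ with $\eps_1,\dots,\eps_j$ nonzero. If $\eps^\alpha=0$, then $\alpha$ has a nonzero coordinate of index $>j$. The same is then true of every $\beta\geq\alpha$, so that $f(\gamma_{t,\eps}(s))=0$ for small $s$.

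Assume that $\eps^\alpha\neq0$. Let $\beta>\alpha$, and let $i$ be the largest index such that $\beta_i\neq\alpha_i$. As $w>|\alpha|$, one has
$$\sum_{i'}(\beta_{i'}-\alpha_{i'})w^{i'-1}\geq w^{i-1}-\sum_{i'<i}\alpha_{i'}w^{i'-1}>0.$$
The first nonzero coefficient of the convergent power series $f(\gamma_{t,\eps}(s))$ is therefore $c(t)\eps^\alpha$.
\end{proof}

\subsection{A counting argument}

The exponent $\alpha$ in Lemma \ref{lemflag} does not depend on $t$. As $t$ varies, each function thus conveys only one bit of information about the arcs $\gamma_{t,\eps}$. We exploit this by letting all possible patterns occur along the $t$-axis.

Fix $k\geq1$ and $\Theta\subset\Sigma$. Choose pairwise disjoint nonempty open intervals $J_T\subset(-1,1)$, indexed by the $k$-tuples $T=(T_1,\dots,T_k)$ of subsets of $\Theta$. For $1\leq l\leq k$, define the semialgebraic set
\begin{equation}
\label{hardsets}
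S_l:=\bigcup_T\,\{(t,x)\in\Omega\mid t\in J_T\text{ and }(\sgn x_1,\dots,\sgn x_{d-1})\in T_l\}.
\end{equation}

\begin{prop}
\label{proplower}
Let $f_1,\dots,f_r$ be real analytic functions on $\Omega$.
\begin{enumerate}[label=(\roman*)]
\item
\label{loweri}
Take $\Theta=\{\pm1\}^{d-1}$. If $f_1,\dots,f_r$ describe each of the sets \eqref{hardsets} on $\{f_0\neq0\}$, for some nonzero real analytic function $f_0$ on $\Omega$, then $r\geq 2^{d-1}k$.
\item
\label{lowerii}
Take $\Theta=\Sigma$ and $k=1$, and assume that $d\geq2$. If $f_1,\dots,f_r$ describe $S_1$ on $\Omega$, then $r\geq2^d$.
\end{enumerate}
\end{prop}

\begin{proof}
In case \ref{lowerii}, set $f_0:=1$. We may assume that no $f_i$ is identically zero. For $0\leq i\leq r$, let $\alpha(i)$ and $c_i$ be attached to $f_i$ by Lemma \ref{lemflag}, and fix $w>\max_i|\alpha(i)|$. In both cases, $\eps^{\alpha(0)}\neq0$ for all $\eps\in\Theta$.

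Let $\Phi_l\subset\{-1,0,1\}^r$ be a set describing $S_l$ as in \eqref{describe}. For $\eta\in\{\pm1\}^r$, put
$$\Psi_l(\eta):=\{\eps\in\Theta\mid(\eta_1\eps^{\alpha(1)},\dots,\eta_r\eps^{\alpha(r)})\in\Phi_l\},$$
and write $\Psi:=(\Psi_1,\dots,\Psi_k)$. Given a $k$-tuple $T$, choose $t\in J_T$ at which none of $c_0,\dots,c_r$ vanishes, and set $\eta_i:=\sgn c_i(t)$. For $\eps\in\Theta$ and small $s>0$, Lemma \ref{lemflag} shows that $\gamma_{t,\eps}(s)$ lies in $\{f_0\neq0\}$ and that $f_i$ has sign $\eta_i\eps^{\alpha(i)}$ at this point. Since this point belongs to $S_l$ exactly when $\eps\in T_l$, we get $\Psi(\eta)=T$. So $\Psi$ maps $\{\pm1\}^r$ onto the set of all $k$-tuples of subsets of $\Theta$, and $r\geq k|\Theta|$. This proves \ref{loweri}.

In case \ref{lowerii}, we have obtained $r\geq2^d-1$. Suppose that equality holds, so that $\Psi$ is bijective. Let $\iota$ be the involution of $\Sigma$ that changes the sign of the last coordinate. Define $\delta\in\{\pm1\}^r$ by $\delta_i:=(-1)^{\alpha(i)_{d-1}}$. Then $\iota(\eps)^{\alpha(i)}=\delta_i\eps^{\alpha(i)}$, and hence $\Psi(\delta\eta)=\iota(\Psi(\eta))$ for all $\eta$. Taking $\eta:=\Psi^{-1}(\varnothing)$ gives $\delta=(1,\dots,1)$. It follows that every subset of $\Sigma$ is stable under $\iota$, which is false.
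\end{proof}

\begin{cor}
\label{corlower}
Let $V$ be a real algebraic set of dimension $d\geq1$. Then $p(V)\geq2^d$, and $\pgen_k(V)\geq2^{d-1}k$ for all $k\geq1$.
\end{cor}

\begin{proof}
The set $V$ is a finite union of Nash submanifolds, each Nash diffeomorphic to an open cube (see \cite[\S2.9]{BCR98}). Hence there is an injective map $\varphi:\Omega\to V$ that is analytic and semialgebraic. Polynomials pull back by $\varphi$ to analytic functions, and an equation of an algebraic subset of dimension $<d$ pulls back to a nonzero function. We apply Proposition \ref{proplower} to the pullbacks of polynomials describing the sets $\varphi(S_l)$. This gives all the assertions, except for the inequality $p(V)\geq2$ when $d=1$.

In that case, consider $S:=[0,\frac12)\subset\Omega$. A continuous function describing $S$ on $\Omega$ would vanish at $0$ and at $\frac12$, since the characteristic function of $S$ is not locally constant there. This is impossible, as exactly one of these two points lies in $S$.
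\end{proof}

\section{Colouring finite coverings}

This section is purely topological. We fix an integer $d\geq1$ and a finite abelian group $H$ of order $m$, written multiplicatively.

\subsection{Orders defined by generic linear forms}
\label{partypes}

Choose real numbers $c_{a,h}$, for $0\leq a\leq d$ and $h\in H$, that are algebraically independent over $\Q$. For $g=(g_0,\dots,g_d)\in H^{d+1}$ and $h\in H$, consider the linear form
$$L_{g,h}(u):=\sum_{a=0}^dc_{a,g_ah}\,u_a$$
on $\R^{d+1}$. Each $u\in\R^{d+1}\setminus\{0\}$ defines a total preorder $\preceq_{g,u}$ on $H$, for which $h\preceq_{g,u}h'$ if and only if $L_{g,h}(u)\leq L_{g,h'}(u)$.

A \emph{type} is a pair $t=(a,\preceq)$, where $0\leq a\leq d$ and where $\preceq$ is equal to $\preceq_{g,u}$ for some $u\neq0$ and some $g$ with $g_a=1$. We write $a(t):=a$, and we let $\cT$ be the set of types. An element $h\in H$ is \emph{tied} for $t$ if there exists $h'\neq h$ with $h\preceq h'\preceq h$.

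\begin{lem}
\label{lemtypes}
\begin{enumerate}[label=(\roman*), leftmargin=2em]
\item
\label{typesi}
For each type, at most $2d$ elements of $H$ are tied.
\item
\label{typesii}
There are at most $(d+1)m^{3d+2}$ types.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $g$ and $u\neq0$. Partition $H$ according to the value of $L_{g,h}(u)$, choose a representative in each class, and let $\rho(h)$ be the representative of the class of $h$. Let $e$ be the number of $h\in H$ with $h\neq\rho(h)$. The $e$ corresponding linear forms $L_{g,h}-L_{g,\rho(h)}$ vanish at $u$. Their $e(d+1)$ coefficients are algebraically independent over $\Q$, because the $m(d+1)$ coefficients of the forms $L_{g,h}$ are. The rank of these forms is therefore $\min(e,d+1)$, and it follows that $e\leq d$. A class with $q\geq2$ elements contributes $q-1\geq q/2$ to $e$. This proves \ref{typesi}.

Let $F(n,q)$ be the maximal number of sign vectors in $\{-1,0,1\}^n$ realized by $n$ linear forms on $\R^q$. The set of points with a given sign vector is convex. When a nonzero form is added, such a set is cut into at most three parts, and it is not cut at all unless it meets the kernel of the new form. Hence $F(n,q)\leq F(n-1,q)+2F(n-1,q-1)$, and $F(n,q)\leq(2n+1)^q$ by induction. For fixed $g$, the preorder $\preceq_{g,u}$ is determined by the signs at $u$ of $\binom m2$ linear forms, so there are at most $(m^2-m+1)^{d+1}\leq m^{2d+2}$ possibilities for it. As there are $(d+1)m^d$ pairs $(a,g)$ with $g_a=1$, assertion \ref{typesii} follows.
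\end{proof}

Set $N:=m+2d(d+1)$. For $0\leq b\leq d$ and $t=(a,\preceq)\in\cT$, we define a map
\begin{equation}
\label{table}
\lambda_{b,t}:H\to\{1,\dots,N\}
\end{equation}
as follows. If $h$ is not tied for $t$, then $\lambda_{b,t}(h)$ is its rank $|\{h'\in H\mid h'\preceq h\}|$, which lies in $\{1,\dots,m\}$. On the tied elements, $\lambda_{b,t}$ is any injection into $\{m+2db+1,\dots,m+2d(b+1)\}$. Such an injection exists by Lemma \ref{lemtypes}\,\ref{typesi}.

\subsection{A colouring with few local forms}

Let $M$ be a compact $\mathcal C^\infty$ manifold of dimension $d$, and let $\pi:E\to M$ be a principal $H$-covering. Suppose given an open cover $U_0,\dots,U_d$ of $M$ and trivializations of $\pi$ over the $U_a$, that is, continuous $H$-equivariant maps $\tau_a:\pi^{-1}(U_a)\to H$.

\begin{prop}
\label{propcolour}
There exist (possibly empty) compact sets $K_{b,t}\subset U_{a(t)}$, for $0\leq b\leq d$ and $t\in\cT$, with the following properties.
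\begin{enumerate}[label=(\roman*)]
\item
\label{coli}
The interiors of the $K_{b,t}$ cover $M$.
\item
\label{colii}
For each $b$, the sets $(K_{b,t})_{t\in\cT}$ are pairwise disjoint.
\item
\label{coliii}
For $1\leq j\leq N$, the map $\pi$ is injective on the compact set
\begin{equation}
\label{colour}
F_j:=\bigcup_{b,t}\,\{y\in\pi^{-1}(K_{b,t})\mid\lambda_{b,t}(\tau_{a(t)}(y))=j\}.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Let $(\phi_a)_{0\leq a\leq d}$ be a partition of unity on $M$ such that $\phi_a$ has its support in $U_a$. Define a continuous height function $\theta:E\to\R$ by
$$\theta(y):=\sum_{a\,:\,\pi(y)\in U_a}\phi_a(\pi(y))\,c_{a,\tau_a(y)}.$$

Fix $x\in M$. Choose $a$ with $x\in U_a$, and use $\tau_a$ to identify $\pi^{-1}(U_a)$ with $U_a\times H$. If $x\in U_{a'}$, let $g_{a'}\in H$ be such that $\tau_{a'}=g_{a'}\tau_a$ on $\pi^{-1}(x)$. Otherwise $\phi_{a'}(x)=0$, and we set $g_{a'}:=1$. With $u:=(\phi_0(x),\dots,\phi_d(x))$, which is nonzero, one has $\theta(x,h)=L_{g,h}(u)$ for all $h\in H$. We attach to $x$ the type $t(x):=(a,\preceq_{g,u})$. By continuity, $x$ has an open neighbourhood $W_x\subset U_a$ such that
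\begin{equation}
\label{persist}
\theta(x,h)<\theta(x,h')\ \Longrightarrow\ \theta(x',h)<\theta(x',h')\quad\text{for all }x'\in W_x\text{ and }h,h'\in H.
\end{equation}

We now refine the cover $(W_x)_{x\in M}$ in the manner of Ostrand \cite{Ost65}. Take a fine triangulation of $M$. For $0\leq b\leq d$, consider the closed stars, in the second barycentric subdivision, of the barycentres of the simplices of dimension $b$. For fixed $b$, these stars are pairwise disjoint, and as $b$ varies they cover $M$. Enlarging them slightly, we get finite families $\cK_0,\dots,\cK_d$ of compact sets whose interiors cover $M$, such that the members of each $\cK_b$ are pairwise disjoint, and such that each member $K$ is contained in some $W_x$. Choose such a point $x=x_K$ for each $K$, and let $K_{b,t}$ be the union of those $K\in\cK_b$ for which $t(x_K)=t$. Then $K_{b,t}\subset U_{a(t)}$, and \ref{coli} and \ref{colii} hold.

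To prove \ref{coliii}, take $y\in F_j$ and set $x':=\pi(y)$. Let $(b,t)$ be an index in \eqref{colour} that accounts for $y$, and set $h:=\tau_{a(t)}(y)$.

If $j\leq m$, then $h$ is not tied for $t$, and it has rank $j$. The point $x'$ lies in $W_x$ for some $x$ with $t(x)=t$. By \eqref{persist}, exactly $j-1$ points of $\pi^{-1}(x')$ are strictly lower than $y$ for the height $\theta$, and the $m-j$ other points are strictly higher. At most one point of $\pi^{-1}(x')$ has this property.

If $j>m$, then $j$ determines $b$, so that $x'$ determines $t$ by \ref{colii}. The element $h$ is tied for $t$, and $\lambda_{b,t}$ is injective on tied elements. Again, $y$ is determined by $j$ and $x'$.
\end{proof}

\begin{rem}
Since the $m$-fold deleted product of a simplex with $m+d$ vertices is $(d-1)$-connected \cite{BSS81}, obstruction theory shows that $E$ is a union of $m+d$ compact sets on which $\pi$ is injective. That argument does not bound the number of ways in which the fibres get coloured. The additional colours in Proposition \ref{propcolour} are what makes the bound of Lemma \ref{lemtypes}\,\ref{typesii} possible.
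\end{rem}

\section{Upper bounds}

We now apply Proposition \ref{propcolour} to a covering built from the signs of local equations of a divisor.

\subsection{Separation by polynomials}

We need two consequences of the Stone--Weierstrass theorem.

\begin{lem}
\label{lemSW}
Let $M\subset\R^n$ be a compact set.
\begin{enumerate}[label=(\roman*)]
\item
\label{SWi}
Let $(K_t)_t$ be at most $2^\nu$ pairwise disjoint compact subsets of $M$, and let $(e_t)_t$ be distinct elements of $\{\pm1\}^\nu$. There exist $\nu$ polynomials whose sign vector is equal to $e_t$ on $K_t$ for all $t$.
\item
\label{SWii}
Let $O_0,\dots,O_d$ be an open cover of $M$. There exist polynomials $u_0,\dots,u_d$ such that the sets $M\cap\{u_b>0\}$ cover $M$ and $M\cap\{u_b>0\}\subset O_b$ for all $b$.
\end{enumerate}
\end{lem}

\begin{proof}
For \ref{SWi}, approximate the coordinates of the continuous map $\bigcup_tK_t\to\{\pm1\}^\nu$ that equals $e_t$ on $K_t$. For \ref{SWii}, let $(\psi_b)$ be a partition of unity subordinate to $(O_b)$, set $\delta:=\frac1{2d+2}$, and choose $u_b$ with $|u_b-(\psi_b-\delta)|<\delta$ on $M$. Then $u_b<0$ where $\psi_b=0$, and $u_b>0$ where $\psi_b\geq\frac1{d+1}$.
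\end{proof}

The next lemma is a variant of a result of Averkov and Br\"ocker on sets with finite intersection \cite[\S2]{AB12}. We include the short proof.

\begin{lem}
\label{lemcontact}
Let $A,B\subset\R^n$ be compact sets whose intersection $Z$ is finite. Assume that, for each $z\in Z$, there is a linear form $\ell_z$ such that $\ell_z(x-z)\geq\|x-z\|$ for all $x\in A$ close to $z$, and $\ell_z(x-z)\leq-\|x-z\|$ for all $x\in B$ close to $z$. Then there is a polynomial that is positive on $A\setminus Z$ and negative on $B\setminus Z$.
\end{lem}

\begin{proof}
We may assume that $A$ and $B$ are nonempty. Let $P$ be a polynomial that vanishes at each $z\in Z$, with differential $\ell_z$. Set $Q(x):=\prod_{z\in Z}\|x-z\|^2$. There is an open neighbourhood $U$ of $Z$ such that $P>Q$ on $(A\cap U)\setminus Z$ and $P<-Q$ on $(B\cap U)\setminus Z$.

The continuous function $\psi(x):=\dist(x,B)-\dist(x,A)$ is positive on $A\setminus Z$ and negative on $B\setminus Z$. Choose $C>0$ such that $CQ|\psi|>|P|+Q$ on the compact set $(A\cup B)\setminus U$, and then a polynomial $R$ such that $|R-C\psi|\leq1$ on $A\cup B$. On $A\setminus Z$, one has $P+QR\geq P-Q+CQ\psi>0$. Likewise, $P+QR<0$ on $B\setminus Z$.
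\end{proof}

\subsection{Divisors with normal crossings}

Let $X$ be a smooth projective variety over $\R$, of pure dimension $d\geq1$ and not necessarily connected. The following two lemmas are standard.

\begin{lem}
\label{lemblowup}
Let $D\subset X$ be a simple normal crossings divisor. After a sequence of blowups with smooth centres lying over $D$, the inverse image of $D$ becomes a simple normal crossings divisor of the form $D_1+\dots+D_d$, where each $D_i$ is smooth (and possibly empty or disconnected).
\end{lem}

\begin{proof}
For $i=d,d-1,\dots,2$ in turn, we perform the following operation, assuming that no point lies on more than $i$ components of the strict transform of $D$. The points lying on exactly $i$ of them form a disjoint union of smooth strata, which we blow up. The total transform of $D$ still has simple normal crossings, the new exceptional divisor and the strict transforms of the earlier ones are smooth, and no point lies on more than $i-1$ components of the strict transform of $D$. At the end, the strict transform of $D$ is smooth. The $D_i$ are this strict transform and the $d-1$ exceptional divisors.
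\end{proof}

\begin{lem}
\label{lemcharts}
Given finitely many line bundles on $X$, there is a cover of $X$ by $d+1$ dense Zariski open subsets $X_0,\dots,X_d$ on each of which all of them are trivial.
\end{lem}

\begin{proof}
A finite set of points of the scheme $X$ lies in an affine open subset, and line bundles on a semilocal scheme are trivial. We may therefore choose inductively an open subset $X_a$ that trivializes the line bundles, and that contains the generic points of $X$ and those of $X\setminus(X_0\cup\dots\cup X_{a-1})$. The complement of $X_0\cup\dots\cup X_a$ has dimension $<d-a$, so it is empty for $a=d$.
\end{proof}

\subsection{The covering of signs}
\label{parcovering}

Let $D=D_1+\dots+D_d$ be a simple normal crossings divisor on $X$ such that each $D_i$ is smooth. Set $M:=X(\R)$ and $M^\circ:=M\setminus D(\R)$. Let $(S_l)_{l\in\Z/k}$ be subsets of $M^\circ$ that are unions of connected components of $M^\circ$.

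Apply Lemma \ref{lemcharts} to the line bundles $\cO_X(D_i-D_d)$. We get rational functions $f_{a,i}$, for $0\leq a\leq d$ and $1\leq i\leq d-1$, such that
\begin{equation}
\label{localeq}
\divisor(f_{a,i})=D_i-D_d\quad\text{on }X_a.
\end{equation}
Set $U_a:=X_a(\R)$ and $H:=\{\pm1\}^{d-1}\times\Z/k$. The quotients $f_{a',i}/f_{a,i}$ are invertible on $X_a\cap X_{a'}$. Their signs form a cocycle with values in the subgroup $\{\pm1\}^{d-1}$ of $H$. This cocycle defines a principal $H$-covering $\pi:E\to M$, with trivializations $\tau_a$ over the $U_a$. By construction, $\pi$ has continuous sections $\sigma_l:M^\circ\to E$, for $l\in\Z/k$, such that
\begin{equation}
\label{section}
\tau_a(\sigma_l(x))=(\sgn f_{a,1}(x),\dots,\sgn f_{a,d-1}(x),l)\quad\text{for }x\in M^\circ\cap U_a.
\end{equation}
Let $E^+$ and $E^-$ be the closures in $E$ of $\bigcup_l\sigma_l(S_l)$ and of $\bigcup_l\sigma_l(M^\circ\setminus S_l)$ respectively.

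\begin{lem}
\label{lemorthants}
Let $y\in E^+\cap E^-$, and set $z:=\pi(y)$. Then $z$ belongs to the finite set $(D_1\cap\dots\cap D_d)(\R)$. Moreover, there exist local coordinates $(x_1,\dots,x_d)$ on $M$ centred at $z$ and a neighbourhood $\widehat W$ of $y$ in $E$ such that all the $x_i$ are nonnegative on $\pi(E^+\cap\widehat W)$ and nonpositive on $\pi(E^-\cap\widehat W)$.
\end{lem}

\begin{proof}
Set $I:=\{i\mid z\in D_i\}$, and choose $a$ with $z\in U_a$. Let $(x_1,\dots,x_d)$ be a regular system of parameters at $z$ such that $x_i$ is a local equation of $D_i$ for $i\in I$. Let $W\subset U_a$ be a small cube centred at $z$ in these coordinates, which does not meet the $D_i$ for $i\notin I$. Put $\xi_i:=x_i$ if $i\in I$, and $\xi_i:=1$ otherwise. In view of \eqref{localeq}, we may assume that $f_{a,i}\,\xi_d/\xi_i$ has constant sign on $W$ for $1\leq i\leq d-1$.

Let $\widehat W$ be the sheet of $E$ over $W$ that contains $y$, and let $l$ be the last coordinate of $\tau_a(y)$. The images of the sections other than $\sigma_l$ do not meet $\widehat W$. Consider
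$$O:=\{x\in W\cap M^\circ\mid\sigma_l(x)\in\widehat W\}.$$
By \eqref{section}, this set is obtained by prescribing the signs of the $\xi_i/\xi_d$, that is, by prescribing the vector $(\sgn\xi_1,\dots,\sgn\xi_d)$ up to a global sign.

As $y\in E^+\cap E^-$, the set $O$ meets both $S_l$ and $M^\circ\setminus S_l$, so it is nonempty and disconnected. If some $\xi_i$ were equal to $1$, the global sign would be determined, and $O$ would be convex in the coordinates $x_i$. Hence $I=\{1,\dots,d\}$, and $O$ is the union of two opposite open orthants of $W$. One of them lies in $S_l$, and the other is disjoint from $S_l$. Changing the signs of some of the $x_i$ finishes the proof.
\end{proof}

Embed $X$ in a projective space. The complement in $X$ of the quadric defined by the sum of the squares of the coordinates is an affine open subset that contains $M$. We fix a closed embedding of it in an affine space $\A^{n'}_\R$, and view $M$ as a compact submanifold of $\R^{n'}$.

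\begin{prop}
\label{propseparate}
Let $F\subset E$ be a compact set on which $\pi$ is injective. There is a polynomial $g$ on $\R^{n'}$ with the following property. For all $x\in M^\circ$ and $l\in\Z/k$ such that $\sigma_l(x)\in F$, one has $g(x)>0$ if $x\in S_l$, and $g(x)<0$ if $x\notin S_l$.
\end{prop}

\begin{proof}
We check that Lemma \ref{lemcontact} applies to the compact sets $A:=\pi(F\cap E^+)$ and $B:=\pi(F\cap E^-)$. Let $z\in A\cap B$. The unique point $y\in F$ above $z$ lies in $E^+\cap E^-$. By Lemma \ref{lemorthants}, the set $A\cap B$ is thus finite and disjoint from $M^\circ$.

Let $(x_1,\dots,x_d)$ and $\widehat W$ be given by that lemma. The map $\pi:F\to\pi(F)$ is a homeomorphism, so the points of $F$ lying above a small enough neighbourhood of $z$ belong to $\widehat W$. Near $z$, all the $x_i$ are therefore nonnegative on $A$ and nonpositive on $B$. Let $\ell$ be a linear form on $\R^{n'}$ whose restriction to $T_zM$ is $\sum_idx_i$. For $x\in M$ close to $z$, one has
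$$\ell(x-z)=\sum_ix_i+O(\|x-z\|^2)\qquad\text{and}\qquad\|x-z\|=O\Big(\sum_i|x_i|\Big).$$
A large multiple of $\ell$ hence satisfies the hypothesis of Lemma \ref{lemcontact} at $z$.

We obtain a polynomial $g$ that is positive on $A\cap M^\circ$ and negative on $B\cap M^\circ$. If $\sigma_l(x)\in F$, then $x\in A$ when $x\in S_l$, and $x\in B$ when $x\notin S_l$. So $g$ has the required property.
\end{proof}

\subsection{Generic descriptions}

\begin{thm}
\label{thgeneric}
Let $V$ be a real algebraic set of dimension $d\geq1$. Fix $k\geq1$, and set $\kappa:=\lceil\log_2k\rceil$. Then $\pgen_k(V)\leq2^{d-1}k+3(d+1)^2(d+\kappa)$.
\end{thm}

\begin{proof}
Let $(S_l)_{l\in\Z/k}$ be semialgebraic subsets of $V\subset\R^n$. The proof has three steps.

\begin{Step}
We reduce to the situation of \S\ref{parcovering}.
\end{Step}

Let $\overline V\subset\A^n_\R$ be the Zariski closure of $V$, with its reduced structure, and let $Y$ be the union of its irreducible components of dimension $d$. Choose finitely many polynomials that describe all the $S_l$ on $V$. Let $Y^\circ\subset Y$ be a smooth dense open subset, disjoint from the other components of $\overline V$, such that each of these polynomials is either zero or invertible on each component of $Y^\circ$. Then $S_l\cap Y^\circ(\R)$ is a union of connected components of $Y^\circ(\R)$.

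By Hironaka's theorem \cite{Hir64} and Lemma \ref{lemblowup}, one can write $Y^\circ=X\setminus D$, where $X$ is smooth and projective and $D=D_1+\dots+D_d$ is as in \S\ref{parcovering}. We use the notation of that subsection for the sets $S_l\cap M^\circ$, where $M^\circ=Y^\circ(\R)$. Every component of $X$ has real points, so polynomials on $\R^{n'}$ define rational functions on $X$.

It suffices to find the stated number of rational functions on $X$ that describe all the $S_l$ on the real points of a dense open subset of $Y^\circ$. Indeed, such a function can be written as $P/Q$, for polynomials $P$ and $Q$ on $\R^n$ such that $Q$ vanishes identically on no component of $Y$. It has the same sign as the polynomial $PQ$ wherever it is defined and $Q\neq0$. Moreover, the complement in $V$ of the real points of a dense open subset of $Y^\circ$ is an algebraic set of dimension $<d$.

\begin{Step}
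We choose the functions and count them.
\end{Step}

The group $H$ has order $m=2^{d-1}k\leq2^{d-1+\kappa}$. As $d+1\leq2^d$, Lemma \ref{lemtypes}\,\ref{typesii} shows that $|\cT|\leq2^\nu$, where
$$\nu:=d+(3d+2)(d-1+\kappa)=3d^2-2+(3d+2)\kappa.$$
Fix distinct elements $e_t\in\{\pm1\}^\nu$ for $t\in\cT$. Apply Proposition \ref{propcolour} to $\pi:E\to M$, to get compact sets $K_{b,t}\subset M$ and $F_1,\dots,F_N\subset E$. We use four families of functions.
\begin{enumerate}[label=(\alph*)]
\item
\label{fa}
The polynomials $u_0,\dots,u_d$ given by Lemma \ref{lemSW}\,\ref{SWii}, where $O_b$ is the interior of $\bigcup_tK_{b,t}$ in $M$.
\item
\label{fb}
For each $0\leq b\leq d$, polynomials $v_{b,1},\dots,v_{b,\nu}$ whose sign vector is $e_t$ on $K_{b,t}$ for all $t$. They exist by Lemma \ref{lemSW}\,\ref{SWi} and Proposition \ref{propcolour}\,\ref{colii}.
\item
\label{fc}
The $(d+1)(d-1)$ rational functions $f_{a,i}$ of \eqref{localeq}.
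\item
\label{fd}
For each $1\leq j\leq N$, the polynomial $g_j$ obtained by applying Proposition \ref{propseparate} to $F_j$. This is allowed by Proposition \ref{propcolour}\,\ref{coliii}.
\end{enumerate}
Since $N=m+2d(d+1)$, the total number of these functions is
$$N+(d+1)(1+\nu+d-1)=m+(d+1)(3d+\nu)\leq2^{d-1}k+3(d+1)^2(d+\kappa).$$

\begin{Step}
\label{Step3}
We show that their signs at $x\in M^\circ\cap U_0\cap\dots\cap U_d$ determine whether $x\in S_l$.
\end{Step}

The signs of the functions \ref{fa} determine the least $b$ such that $u_b(x)>0$. For this $b$, the point $x$ lies in $K_{b,t}$ for a unique type $t$, which is determined by the signs of the functions \ref{fb}. By \eqref{section}, the signs of the functions \ref{fc} determine $h:=\tau_{a(t)}(\sigma_l(x))$, and hence the integer $j:=\lambda_{b,t}(h)$. The definition \eqref{colour} shows that $\sigma_l(x)\in F_j$. By the choice of the functions \ref{fd}, one has $x\in S_l$ if and only if $g_j(x)>0$.
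\end{proof}

\subsection{Exact descriptions}

It remains to add up the contributions of all dimensions.

\begin{thm}
\label{thexact}
Let $V$ be a real algebraic set of dimension $\leq d$. Every semialgebraic subset of $V$ is described on $V$ by at most $2^d+(d+2)^4$ polynomials.
\end{thm}

\begin{proof}
We prove by induction on $d\geq0$ that
$$r_d:=2^d+\sum_{e=1}^d\big(3e(e+1)^2+1\big)$$
polynomials suffice. If $d=0$, then $V$ is finite, and one polynomial is enough.

Let $d\geq1$, and let $S\subset V$ be semialgebraic. By Theorem \ref{thgeneric} with $k=1$, there are an algebraic subset $V'\subset V$ of dimension $<d$ and $2^{d-1}+3d(d+1)^2$ polynomials that describe $S$ on $V\setminus V'$. (If $\dim V<d$, take $V':=V$.) By the induction hypothesis, $r_{d-1}$ polynomials describe $S$ on $V'$. Finally, $V'$ is the zero set of a single polynomial. Taken together, these
$$2^{d-1}+3d(d+1)^2+r_{d-1}+1=r_d$$
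polynomials describe $S$ on $V$. This completes the induction, and the theorem follows because
$$r_d-2^d\leq3\sum_{e=1}^d(e+1)^3\leq\tfrac34(d+2)^4.\qedhere$$
\end{proof}

\begin{rem}
\label{remuniversal}
The set $\cT$, the maps \eqref{table} and the vectors $e_t$ can be chosen once and for all in terms of $d$ and $k$. The rule in Step \ref{Step3} of the proof of Theorem \ref{thgeneric} is then independent of $V$ and of the $S_l$. The induction in the proof of Theorem \ref{thexact} preserves this independence. Consequently, there is a single set $\Phi_d\subset\{-1,0,1\}^{r_d}$ such that every semialgebraic subset of every real algebraic set $V$ of dimension $\leq d$ has the form \eqref{describe}, with $W=V$ and $\Phi=\Phi_d$, for suitable polynomials $f_1,\dots,f_{r_d}$.
\end{rem}

\end{document}
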